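\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\p}{\bar p}
\newcommand{\q}{\bar q}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\far}{\mathrm{far}}

\begin{document}

\title{The largest entry of a critical eigenvector}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine the law of the largest entry of an eigenvector of an $N\times N$ ultrametric random matrix in two critical regimes. The hopping at distance $r$ is either of size $b/(r\log r)$ with any fixed $b>0$, or of size $b/r$ with $(\log N)^{-1}\ll b\ll(\log N)^{-35/36}$. Divided by
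$$e^{-t\Phi'(\p)}\,t^{-\frac{3}{2(1+\p)}},\qquad\text{where }\ \Phi(p)=2\sqrt\pi\,\frac{\Gamma(p+\frac12)}{\Gamma(p)},$$
the largest squared entry converges in law to a Fr\'echet variable scaled by the limit of a derivative martingale. Here $t$ is proportional to the total hopping out of a site, and $\p$ maximises $\Phi(p)/(1+p)$. We also prove a freezing transition for the inverse participation ratios. The proof shows that the eigenvector follows a homogeneous fragmentation process, accurately enough to resolve its extremes.
\end{abstract}

\section{Introduction}

At the Anderson transition between localised and extended states, a unit eigenvector $\psi$ of a disordered system with $N$ sites is expected to be \emph{multifractal}. This means that the inverse participation ratios
$$P_q(\psi):=\sum_x|\psi(x)|^{2q}$$
have means of order $N^{-\tau(q)}$ for a nonlinear function $\tau$. Fyodorov and Giraud~\cite{FG} conjectured that $\log|\psi(x)|^2$ then belongs to the universality class of \emph{logarithmically correlated fields}, whose prototype is the branching random walk. If $\q$ solves $\q\tau'(\q)=\tau(\q)$, the prediction is
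\begin{equation}\label{FGpred}
\log\max_x|\psi(x)|^2=-\tau'(\q)\log N-\frac{3}{2\q}\log\log N+O(1).
\end{equation}
The class is recognised by three features. The coefficient of the second term is $\frac32$, where independent entries would give $\frac12$. The last term has a randomly shifted Gumbel law. Finally, the typical behaviour of $P_q$ freezes at $q=\q$.
\medskip

A mechanism for this is suggested by the renormalisation scheme of Levitov~\cite{Lev} and of Mirlin and Evers~\cite{ME}. When the hopping is weak, an eigenvector occasionally resonates with a distant one, and the two share their mass. Neglecting everything else leads to a recursion for the law of $P_q$. Fyodorov, Kupiainen and Webb~\cite{FKW} took this recursion as given, related it to branching random walks, and proved that it has a phase transition, which they expected to be a freezing transition.

In continuous time the recursion describes a homogeneous fragmentation with infinite dislocation measure. For such processes Kyprianou, Lane and M\"orters~\cite{KLM} proved that the largest fragment has the $\frac32$ correction. The limit law follows from the work of A\"id\'ekon~\cite{Aid} and Madaule~\cite{Mad}, see Dadoun~\cite{Dad}.

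These theorems concern branching models. For the matrices themselves, von Soosten and Warzel~\cite{SW} established the localised phase of the ultrametric ensemble up to, but excluding, the critical point. Localisation lengths of power-law band matrices are studied in~\cite{FYY}. Eigenvector extremes in the Rosenzweig--Porter model, which has a single scale of hopping, are studied in~\cite{FSS}. We know of no ensemble for whose eigenvectors the three features above have been proved.
\medskip

In this paper we prove all three for the real symmetric form of the ultrametric ensemble of Fyodorov, Ossipov and Rodriguez~\cite{FOR}, in two regimes. The matrix has $N=2^n$ sites and a standard Gaussian diagonal. Its entries at hierarchical distance $2^j$ are Gaussian of size $b_j2^{-j}$.

In the first regime $b_j=b/(j+1)$ with arbitrary $b>0$. This is the hierarchical version of the ensembles that Chen, Giraud, Gong and Lemari\'e~\cite{CGGL} proposed for the Anderson transition in infinite dimension. In the second regime $b_j=b$ does not depend on $j$, as at the critical point of~\cite{FOR}, and $b\to0$ while $b\log N\to\infty$ at a restricted rate. Let $\varrho$ be the density of states and $t=\varrho\sum_{y\ne x}\E|H_{xy}|$. Theorem~\ref{main} states that
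$$\log\max_x\psi(x)^2+t\,\Phi'(\p)+\frac{3}{2(1+\p)}\log t$$
converges in law to a randomly shifted Gumbel variable. It also identifies the limit laws of $P_q$ on both sides of $\q=1+\p\approx2.4056$. We do not prove \eqref{FGpred} for couplings bounded away from zero, nor for Euclidean distance.
\medskip

The main difficulty is that the largest entries carry an exponentially small part of the mass. It is therefore not enough that Levitov's approximation holds with high probability. Its errors must remain small under a law biased by $|\psi(x)|^{2\q}$, and most of the paper is devoted to showing this.

\section{Preliminaries and Main Result}

A \emph{block of level $j$} is a set $\{k2^j+1,\dots,(k+1)2^j\}$ with $k\ge0$. We write $A_j=\{1,\dots,2^j\}$ and $B_j=A_{j+1}\setminus A_j$.

\begin{definition}
Let $b_0\ge b_1\ge\dots>0$ and $\sigma_j=b_j2^{-j}$. The \emph{ultrametric ensemble} is the real symmetric array $H$ whose entries $H_{xy}$, $x\le y$, are independent centred Gaussians with the following variances. The variance of $H_{xx}$ is $1$. The variance of $H_{xy}$ is $\sigma_j^2$ if the smallest block containing $x$ and $y$ has level $j+1$. We write $H_n$ for the restriction of $H$ to $A_n$, and $\F_n$ for the $\sigma$-algebra it generates.
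\end{definition}

We let $n\to\infty$ in one of two regimes:
\begin{itemize}
\item[(A)] $b_j=b/(j+1)$, with $b>0$ fixed;
\item[(B)] $b_0=\dots=b_{n-1}=b$, where $b=b(n)$ satisfies $nb\to\infty$ and $n^{35/36}b\to0$.
\end{itemize}

Fix an energy $E\in\mathbb R$. Let $\gamma_k$ be the centred normal density with variance $1/k$, and let $\rho=\gamma_1$. For non-empty $D\subseteq A_n$ write $H_n=H^D+\omega1_D$, where $\omega$ is the average of the diagonal entries in $D$. Then $\omega$ has density $\gamma_{|D|}$ and is independent of $H^D$. We use $\sum_{\omega:D}$ for a sum over those real $\omega$ for which $H^D+\omega1_D$ has eigenvalue $E$, and $\psi$ for the corresponding unit eigenvector. Functions of eigenvectors are always even. For a function $F$ of the matrix, put
$$\mu_n[F]:=2^{-n}\,\E\sum_{\omega:A_n}\gamma_{2^n}(\omega)F(H^{A_n}+\omega),\qquad \varrho_n:=\mu_n[1],\qquad \bP_n:=\mu_n/\varrho_n .$$
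Integrating over $E$ shows that $\varrho_n$ is the density of states. It also shows that $\bP_n$ describes a uniformly chosen eigenvector, conditioned to have eigenvalue $E$. Its expectation is $\bE_n$. Lemma~\ref{dos} shows that $\varrho_n$ has a limit $\varrho>0$, which equals $\rho(E)$ in case (B). We set
$$t:=\sqrt{2/\pi}\;\varrho\sum_{j<n}b_j .$$

Next let $\nu(ds)=(s(1-s))^{-3/2}ds$ on $(0,1)$. Let $X(t)=(X_1(t),X_2(t),\dots)$ be the ranked sizes in the conservative homogeneous fragmentation, started from unit mass, in which each fragment splits into proportions $s$ and $1-s$ at rate $\frac12\nu(ds)$, see~\cite{Ber06}. Then $\E\sum_iX_i(t)^{1+p}=e^{-t\Phi(p)}$, where
$$\Phi(p)=\int_0^1(1-s^p)\,s\,\nu(ds)=2\sqrt\pi\,\frac{\Gamma(p+\frac12)}{\Gamma(p)} .$$
The function $\Phi(p)/(1+p)$ has a unique maximiser $\p\approx1.4056$, and its maximum is $\Phi'(\p)$. Put
$$\q:=1+\p,\qquad a(t):=e^{-t\Phi'(\p)}(1+t)^{-3/(2\q)} .$$
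By~\cite{Ber03,BR} the martingale limits
$$M_q:=\lim_{t\to\infty}e^{t\Phi(q-1)}\sum_iX_i(t)^q\quad(1<q<\q),\qquad
Z:=-\lim_{t\to\infty}\sum_i\big(\q\log X_i(t)+t\Phi(\p)\big)e^{t\Phi(\p)}X_i(t)^{\q}$$
exist and lie in $(0,\infty)$ almost surely. Here is our main result.

\begin{thm}\label{main}
Fix $E\in\mathbb R$ and assume (A) or (B). There are constants $c,c_q\in(0,\infty)$ such that the following hold under $\bP_n$ as $n\to\infty$.
\begin{itemize}
\item[(i)] For every $y>0$,
$$\bP_n\Big(\max_x\psi(x)^2\le y\,a(t)\Big)\ \longrightarrow\ \E\exp\big(-c\,y^{-\q}Z\big).$$
\item[(ii)] If $2\le q<\q$, then $e^{t\Phi(q-1)}P_q$ converges in law to $c_qM_q$.
\item[(iii)] If $q>\q$, then $a(t)^{-q}P_q$ converges in law to $(c_qZ)^{q/\q}\,\Upsilon$, where $\Upsilon$ is independent of $Z$ and $\E e^{-y\Upsilon}=\exp(-y^{\q/q})$.
\end{itemize}
\end{thm}

When $t$ stays bounded, the fragmentation itself appears in the limit.

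\begin{thm}\label{kinetic}
Let $b_0=\dots=b_{n-1}=b(n)$ and suppose that $\sqrt{2/\pi}\,\rho(E)\,nb\to t_*<\infty$. Under $\bP_n$, the decreasing rearrangement of $(\psi(x)^2)$ converges to $X(t_*)$ in the sense of finite-dimensional distributions.
\end{thm}

The role of the tagged fragment in~\cite{KLM} is played here by a tagged site, the \emph{root} $o=1$, with basis vector $e_o$. Let $G_n(\eta)$ be the resolvent at $E+i\eta$ of the restriction of $H$ to $A_n\setminus\{o\}$, extended by a zero row and column at $o$. Define
$$u_n(\eta):=e_o-G_n(\eta)H_ne_o,\qquad R_n(\eta):=\|u_n(\eta)\|^2\ge1 .$$
We omit $\eta$ when it is zero, and put $\Sigma_n:=\langle H_ne_o,G_nH_ne_o\rangle$ and $w_n:=\rho(E+\Sigma_n)$. None of these depends on $H_{oo}$. By the spectral theorem,
\begin{equation}\label{mono}
R_n(\eta)\ \text{is nonincreasing},\qquad \eta^2R_n(\eta)\ \text{is nondecreasing},\qquad R_n\le(1+\eta^2\|G_n\|^2)R_n(\eta).
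\end{equation}
The following form of spectral averaging is our many-to-one lemma.

\begin{lem}\label{mt1}
For $F\ge0$ and non-empty $D\subseteq A_n$,
\begin{equation}\label{KR}
\mu_n\big[\|1_D\psi\|^2F\big]=2^{-n}\,\E\sum_{\omega:D}\gamma_{|D|}(\omega)F(H^D+\omega1_D).
\end{equation}
In particular, let $(F_x)_{x\in A_n}$ be non-negative and equivariant under the permutations that preserve the block structure. Then
\begin{equation}\label{spine}
\mu_n\Big[\sum_x\psi(x)^2F_x\Big]=\E[w_nF_o],
\end{equation}
where on the right $H_{oo}$ is replaced by $E+\Sigma_n$, so that $\psi=u_n/\sqrt{R_n}$.
\end{lem}

\begin{proof}
Fix the off-diagonal entries. The diagonals for which $E$ is a simple eigenvalue form a smooth hypersurface with normal vector $\mathbf n=(\psi(x)^2)_x$. Almost every line in direction $1_D$ avoids the diagonals for which $E$ is multiple, because the Schur complement on $D$ almost surely exists and has simple spectrum. By the area formula for the projection along $1_D$, the right side of \eqref{KR} is obtained by integrating $2^{-n}\|1_D\psi\|^2\|\mathbf n\|^{-1}F\prod_x\rho(H_{xx})$ over the hypersurface. The case $D=A_n$ identifies this with the left side.

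For $D=\{o\}$ the sum has the single term $\omega=E+\Sigma_n$. This gives \eqref{spine}, since the permutations act transitively.
\end{proof}

From now on we assume $\sum_jb_j^{15/14}\le K<\infty$. In (B) and in Theorem~\ref{kinetic} we arrange this by continuing the sequence geometrically. Fix $q\ge2$ and let $p=q-1$. Let $g$ be a finite combination, with positive coefficients, of powers $y^r$ with $r\ge q$. Constants $C$ may change from line to line and depend only on $E,K,q,g$. For $\lambda>0$ and any vector $\psi$ put
$$U(\psi):=1-\exp\Big(-\sum_xg\big(\lambda\psi(x)^2\big)\Big).$$
We have $yg'(y)\le Cg(y)$ and $g(y)e^{-g(y)}\le Cy^q$. Differentiation therefore gives
\begin{equation}\label{Ulip}
|U(\psi)-U(\tilde\psi)|\le C\lambda^q\sum_x\big||\psi(x)|^{2q}-|\tilde\psi(x)|^{2q}\big|,\qquad
|s\,\partial_sU(\sqrt s\,\psi)|\le C\,U(\sqrt s\,\psi).
\end{equation}
Define $f_n(\lambda):=1-\bE_n[U(\psi)]$, $\ h_n:=\sqrt{2/\pi}\,\varrho_nb_n$, $\ t_n:=\sum_{j<n}h_j$, and
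$$\Q f(\lambda):=\frac12\int_0^1\big[f(s\lambda)f((1-s)\lambda)-f(\lambda)\big]\,\nu(ds).$$
If $f(\lambda)=1-\E U(\psi)$ for some random vector or sequence $\psi$, then \eqref{Ulip} shows that
\begin{equation}\label{Qbound}
|f(s\lambda)f((1-s)\lambda)-f(\lambda)|\le C\lambda^q\,\E[P_q(\psi)]\,\min(s,1-s).
\end{equation}

Both theorems will be deduced from two statements:
\begin{gather}
e^{t_n\Phi(p)}\,\bE_n[P_q]\le C\ \text{ for all $n$, and in case (A) this sequence has a positive limit;}\label{S1}\\[4pt]
\big|f_{n+1}(\lambda)-f_n(\lambda)-h_n\Q f_n(\lambda)\big|\le C\,b_n^{15/14}\,\lambda^qe^{-t_n\Phi(p)}\quad\text{for all $n$ and $\lambda$.}\label{S2}
\end{gather}
The second is the Levitov--Mirlin--Evers recursion with an error bound. The factor $e^{-t_n\Phi(p)}$ is what makes it usable at the scale of the largest entry.

We prove \eqref{S1} in Section~3 and \eqref{S2} in Section~4. In Section~5 we deduce the theorems, and in Section~6 we compare them with the predictions. The resolvent estimates that we use are collected in the appendix, Section~7. We write $\|\A\|_*:=\|\A\|_{\HS}+|\tr\A|$.

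\section{Proof of \eqref{S1}}

We study the step from level $n$ to level $n+1$. Write $M=2^n$ and $\gamma=\gamma_M$, and drop the index $n$ from $A_n,B_n,b_n,\sigma_n,h_n$. Let
$$H_{n+1}=\begin{pmatrix}H_A&W\\W^{T}&H_B\end{pmatrix},\qquad \A=G_n,\qquad \B=(H_B-E)^{-1},\qquad u=\frac{u_n}{\sqrt{R_n}},\qquad (u',v')=\frac{u_{n+1}}{\sqrt{R_n}}.$$
Then
\begin{equation}\label{step}
u'=u-\A Wv',\qquad v'=-\B W^Tu',\qquad \Sigma_{n+1}-\Sigma_n=R_n\delta,\quad\text{where }\delta:=-\langle u,Wv'\rangle .
\end{equation}
The first two identities say that $(H_{n+1}-E)u_{n+1}$ vanishes off the root. For the third, set $H_{oo}=E+\Sigma_{n+1}$ and expand $\langle(H_{n+1}-E)u_n,u_{n+1}\rangle=0$.

We approximate $(u',v')$ by $(u,v)$, where $v:=-\B W^Tu$. Let $(E+\xi_i,\phi_i)$ be the eigenpairs of $H_B$. Then $v=\sum_i\sigma\zeta_i\phi_i/\xi_i$, with independent standard Gaussians $\zeta_i$ that are independent of $H_A$ and $H_B$. Let $S:=(1+\|v\|^2)^{-1}$, and let $\phi$ be the $\phi_i$ with the smallest $|\xi_i|$. Put
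$$I:=\{i:|\xi_i|\le b^{2/3}/M\},\qquad v^{\far}:=\sum_{i\notin I}\frac{\sigma\zeta_i\phi_i}{\xi_i},\qquad \chi_i:=1\wedge\frac{\gamma(M^{-1}\tr H_B-\xi_i)}{\gamma(M^{-1}\tr H_B)} .$$
The first lemma produces the dislocation measure.

\begin{lem}\label{res}
We have
\begin{equation}\label{resa}
\E\Big[|I|(|I|-1)+\|v^{\far}\|^2+\sum_{i\in I}(1-\chi_i)\Big]\le Cb^{4/3}.
\end{equation}
If $F(s,\phi)$ is $L$-Lipschitz in $s\in[0,1]$ and $F(1,\cdot)=0$, then
\begin{equation}\label{resb}
\Big|\E F(S,\phi)-h\int_0^1\bE_n[F(s,\psi)]\,s\,\nu(ds)\Big|\le CLb^{4/3}.
\end{equation}
\end{lem}

\begin{proof}
Let $\ell=b^{2/3}$. The first two terms in \eqref{resa} have means at most $C\ell^2$ and $Cb^2/\ell$, by \eqref{WM}.

Integrating over the average diagonal entry of $H_B$ gives, for $\tilde F\ge0$,
\begin{equation}\label{shift}
\E\sum_{i\in I}\tilde F(\xi_i,\phi_i)=M\int_{|\xi|\le\ell/M}\mu_n\big[\tilde F(\xi,\psi)\,J_\xi\big]\,d\xi,\qquad J_\xi:=e^{-\xi\tr H_n-M\xi^2/2}.
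\end{equation}
The same computation gives $\E\sum_{i\in I}(1-\chi_i)=M\int_{|\xi|\le \ell/M}\mu_n[(J_\xi-1)_+]\,d\xi$. By \eqref{spine}, all exponential moments of $|\tr H_n|/M$ under $\mu_n$ are bounded uniformly in $n$. Hence $\mu_n|J_\xi-1|\le C\ell$ on the range of integration, and \eqref{resa} follows.

Let $S(\xi,\zeta)=(1+\sigma^2\zeta^2/\xi^2)^{-1}$. If $|I|\le1$, then $F(S,\phi)$ differs from $\sum_{i\in I}F(S(\xi_i,\zeta_i),\phi_i)$ by at most $L\|v^{\far}\|^2$. The event $|I|\ge2$ contributes at most $CL\ell^2$. Now apply \eqref{shift}. Replacing $J_\xi$ by $1$ costs $CL\ell^2$, and then extending the integral to $\mathbb R$ costs $CLb^2/\ell$.

Substitute $\xi=\sigma|\zeta|y$ and use $M\sigma\varrho_n\E|\zeta|=h$. The main term becomes $h\int_{\mathbb R}\bE_n[F(y^2/(1+y^2),\psi)]\,dy$. The image of Lebesgue measure under $y\mapsto y^2/(1+y^2)$ is $s\,\nu(ds)$.
\end{proof}

We measure the error in our approximation by
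$$\Delta:=1\wedge\Big\{\|u'-u\|+|\delta|\,(M+\|\A\|)+\mathfrak e\,(\|v\|+\mathfrak e)\Big\},\qquad
\mathfrak e:=\|v'-v\|+3|\delta|\,\|\B W^T\A\| .$$
If $\Delta\le c_0$, a small absolute constant, then
\begin{equation}\label{Rstep}
R_{n+1}=R_nS^{-1}(1+O(\Delta)).
\end{equation}
Let $Y:=1+\|\A\|_*/M$ and $Y':=1+\|\B\|_*/M$. By Lemma~\ref{trace}, both have bounded moments of every order less than one.

\begin{lem}\label{Delta}
We have $\E[\Delta\mid\F_n]\le Cb^{7/6}Y^{2/3}$. In particular $\E\Delta\le Cb^{7/6}$.
\end{lem}

\begin{proof}
Condition on $H_A$ and $H_B$, and let $\kappa=b^2YY'$. Suppose $\kappa\le1$, and apply Lemma~\ref{ito} with $\alpha=MY$ and $\beta=MY'$. It gives an event $\Omega$ with $\PP(\Omega^c)\le C\kappa$ and
$$\E\big[\|u'-u\|+|\delta|MY;\Omega\big]\le C\kappa,\qquad \E[\mathfrak e;\Omega]\le C\sqrt\kappa\,bY' .$$
For the second bound we used $\E\|\B W^T\A\|_{\HS}^2=\sigma^2\|\A\|_{\HS}^2\|\B\|^2_{\HS}$. We also have $\E\|v\|\le bY'$.

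Apply $1\wedge y\le y^{7/18}$ to the last term of $\Delta$, followed by the Cauchy--Schwarz and Jensen inequalities. This yields
$$\E[\Delta\mid H_A,H_B]\le C\kappa^{7/12}+C\big(\sqrt\kappa\,b^2Y'^2\big)^{7/18}\le Cb^{7/6}\,Y^{7/12}\,Y'^{\,35/36}.$$
This bound is trivial when $\kappa>1$. It remains to average over $H_B$.
\end{proof}

The next lemma carries such estimates over to the biased law. The bias depends on all earlier levels, but a large value of $Y$ is unlikely to have been caused by a much earlier one. Put
$$\theta_j:=\E R_j(\sigma_j)^{-p},\qquad \bar\theta_n:=\sum_{j\le n}2^{-(n-j)/4}\theta_j,\qquad \Lambda:=R_n(\sigma_n)^{-p}+R_{n+1}(\sigma_{n+1})^{-p}.$$
Note that $\bar\theta_n\ge M^{-1/4}$, since $\theta_0=1$. By \eqref{mono}, $\Lambda\ge R_n^{-p}+R_{n+1}^{-p}$.

\begin{lem}\label{tilt}
If $0\le D\le1$ and $\E[D\mid\F_n]\le\epsilon Y^{2/3}$, then $\E[\Lambda D]\le C\epsilon^{0.99}\,\bar\theta_n$.
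\end{lem}

\begin{proof}
Let $j\le n$. By \eqref{mono} and Lemma~\ref{stab}, $\E[\Lambda^{100}\mid\F_j]^{1/100}\le CR_j(\sigma_j)^{-p}$. Thus, for any event $\mathcal E$, H\"older's inequality gives
\begin{equation}\label{holder}
\E[\Lambda D;\mathcal E]\le C\,\E\Big[R_j(\sigma_j)^{-p}\;\E[D1_{\mathcal E}\mid\F_j]^{0.99}\Big].
\end{equation}
Taking $j=n$, the event $\{Y\le4\}$ contributes at most $C\epsilon^{0.99}\theta_n$.

Next let $l\ge0$ and $\eta=2^{-l}/M$, and suppose $3\cdot2^l<Y-1\le3\cdot2^{l+1}$. By \eqref{realaxis} we have $\eta|\tr G_n(\eta)|>\frac12$. So for some $j<n$,
$$\eta\,|\tr(1_{B_j}G_n(\eta))|>\tfrac14(n-j)^{-2}.$$
Let $\mathcal E_{j,l}\in\F_n$ be the event that this inequality holds and $Y$ lies in the stated range. Apply Lemma~\ref{trace} to the diagonal entries in $B_j$, which are independent of $\F_j$. It gives
$$\PP(\mathcal E_{j,l}\mid\F_j)\le C(n-j)^42^{-(n-j)-l}.$$
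Hence $\E[D1_{\mathcal E_{j,l}}\mid\F_j]\le C\epsilon\,2^{-l/3}2^{-(n-j)/2}$. Insert this in \eqref{holder} and sum over $j$ and $l$.
\end{proof}

Set $\varepsilon_n:=b_n^{8/7}\bar\theta_n$. The last two lemmas and the bound $\bar\theta_n\ge M^{-1/4}$ give
\begin{equation}\label{eps}
\E[\Lambda\Delta]+M^{-1/2}(\E\Delta)^{0.99}\le C\varepsilon_n .
\end{equation}
For a $1$-Lipschitz function $w:\mathbb R\to[0,1]$ let $\Theta_n(w):=\E[w(\Sigma_n)R_n^{-p}]$. By \eqref{spine},
$$\mu_n[P_q]=\Theta_n(\rho(E+\cdot))\le\bar\theta_n .$$
Since $p\ge1$, we have $R_n^{-p}|w(\Sigma_{n+1})-w(\Sigma_n)|\le|\delta|$, and this is at most $\Delta/M$ when $\Delta<1$. Together with \eqref{Rstep} this gives
$$\big|w(\Sigma_{n+1})R_{n+1}^{-p}-w(\Sigma_n)R_n^{-p}S^p\big|\le C(\Lambda+M^{-1})\Delta .$$
The variable $S$ is independent of $\F_n$, and $\E S^p=1-h\Phi(p)+O(b^{4/3})$ by \eqref{resb}. So the quantities $x_n(w):=e^{t_n\Phi(p)}\Theta_n(w)$ and $y_n:=e^{t_n\Phi(p)}\bar\theta_n$ satisfy
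\begin{equation}\label{xrec}
|x_{n+1}(w)-x_n(w)|\le Cb_n^{8/7}y_n,\qquad\text{uniformly in }w .
\end{equation}

To close the recursion, note that \eqref{mono} gives $R_n(\sigma_n)^{-p}-R_n^{-p}\le C\Lambda\,(1\wedge bY)^{2/3}$. By Lemma~\ref{tilt}, $\theta_n\le\Theta_n(1)+Cb_n^{1/2}\bar\theta_n$. Also $\bar\theta_{n+1}=2^{-1/4}\bar\theta_n+\theta_{n+1}$. Therefore
\begin{equation}\label{yrec}
y_{n+1}\le0.9\,y_n+2x_{n+1}(1)
\end{equation}
as soon as $b_n$ is small, which is the case for all $n\ge C$. It follows that $y_n\le C\max_{j\le n}x_j(1)$. Gronwall's lemma applied to \eqref{xrec} now yields
\begin{equation}\label{thetabar}
\bar\theta_n\le Ce^{-t_n\Phi(p)} .
\end{equation}
Since $\varrho_n\ge1/C$, this proves the bound in \eqref{S1}. It also shows that, in case (A), $x_n(w)$ converges to a limit $x_\infty(w)$, uniformly in $w$.

It remains to show that $x_\infty(\rho(E+\cdot))>0$. Suppose first that $x_\infty(1)=0$. Then \eqref{xrec} gives $x_n(1)=o(\sup_{j\ge n}y_j)$. By \eqref{yrec}, $y_n$ decays geometrically, and hence so does $\E R_n^{-p}$.

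On the other hand, $\E\Delta$ is summable in $n$, so almost surely \eqref{Rstep} holds at all large levels with summable errors. Moreover $\E\log(1/S)\le C\E\|v\|^{1/2}\le Cb_n^{1/2}\to0$. Thus $n^{-1}\log R_n\to0$ in probability, which is a contradiction.

So $x_\infty(1)>0$. By the uniform convergence, $x_\infty(w)>0$ for some compactly supported $w$. Such a $w$ is bounded by a multiple of $\rho(E+\cdot)$. This proves \eqref{S1}. \qed

\section{Proof of \eqref{S2}}

We keep the notation of Section~3. Under $\mu_{n+1}$ write $\psi=(\psi_A,\psi_B)$ and $m=\|\psi_A\|^2$. Our aim is to identify the two halves of $\psi$ with eigenvectors of $H_A$ and $H_B$, and to find their joint law.

Say that $\psi$ is \emph{matched} if $H_A$ has a unit eigenvector $\varphi$ with $\langle\varphi,\psi_A\rangle^2>m/2$. In that case let $E+\xi$ be its eigenvalue, and define
$$\chi:=1\wedge\frac{\gamma(M^{-1}\tr H_A-\xi)}{\gamma(M^{-1}\tr H_A)},\qquad v_\varphi:=-\B W^T\varphi .$$
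Otherwise put $\chi=0$. Let $\chi'$ and $\varphi'$ be the corresponding objects with the roles of $A$ and $B$ exchanged. In this section $S$ and $v^{\far}$ are formed from $v_\varphi$ in place of $v$.

We compare two measures. The first is $\tilde\mu:=2m\,\mu_{n+1}$. Under the second, $\hat\mu$, the vector $\varphi$ is distributed according to $\mu_n$, and $(W,H_B)$ is independent of it and has its original law. Lemma~\ref{res} applies under $\hat\mu$.

\begin{lem}\label{dom}
For every $F=F(\varphi,W,H_B)\ge0$ we have $\tilde\mu[\chi F]\le\hat\mu[F]$.
\end{lem}

\begin{proof}
By \eqref{KR}, $\tilde\mu[\chi F]=M^{-1}\E\sum_{\omega:A}\gamma(\omega)\chi F$. Fix everything except $\omega$, and write $H_A=H^\circ+\omega$. As $\omega$ runs through the sum, $\psi_A/\sqrt m$ runs through an orthonormal eigenbasis of $H^\circ-W\B W^T$. So each eigenvector $\varphi$ of $H^\circ$ is matched at most once. When it is, $\omega-\xi$ is the shift that gives $\varphi$ the eigenvalue $E$, and $\gamma(\omega)\chi\le\gamma(\omega-\xi)$. The claim now follows from the definition of $\mu_n$.
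\end{proof}

For $x\in A$ let $\Delta_x$ be the quantity $\Delta$ computed with root $x$. We set $\Delta_x=1$ if one of the resolvents involved does not exist. The next lemma is stated for the root $o$, and holds for every root by symmetry.

\begin{lem}\label{point}
If $\Delta\le c_0$, then $\psi$ is matched, and
\begin{gather*}
\varphi(o)^2=R_n^{-1}(1+O(\Delta)),\qquad \psi(o)^2=m\,\varphi(o)^2(1+O(\Delta)),\\
|m-S|\le C\Delta,\qquad 1-\chi\le2\Delta(1+|\tr H_A|)/M .
\end{gather*}
Moreover, $\psi_B$ is a multiple of a vector at distance at most $2\sqrt\Delta$ from $v_\varphi$.
\end{lem}

\begin{proof}
Here $\psi$ is proportional to $(u',v')$, and $H_{oo}=E+\Sigma_{n+1}$. Let $u_\xi:=(1-\xi\A)^{-1}u$. The resolvent identity shows that changing the energy from $E$ to $E+\xi$ has two effects. It turns $u_n$ into $\sqrt{R_n}\,u_\xi$, and it increases $E+\Sigma_n$ by $R_n\xi\langle u,u_\xi\rangle$. By \eqref{step}, $u_\xi$ is therefore an eigenvector of $H_A$ with eigenvalue $E+\xi$ whenever $\xi\langle u,u_\xi\rangle=\delta$.

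Since $|\delta|\,\|\A\|\le c_0$, the intermediate value theorem gives a solution with $|\xi|\le2|\delta|\le2\Delta/M$. From $u_\xi=u+\xi\A u_\xi$ we get
$$\|u_\xi-u\|\le3\Delta,\qquad \|\B W^Tu_\xi+v\|\le3|\delta|\,\|\B W^T\A\| .$$
Also $\|u'-u\|\le\Delta$, so $\psi$ is matched with $\varphi=u_\xi/\|u_\xi\|$.

The first two assertions follow from $u_\xi(o)=u'(o)=R_n^{-1/2}$. Both $m$ and $S$ equal $(1+\|v\|^2)^{-1}(1+O(\Delta))$, which gives the third. The fourth follows from $1-\chi\le|\xi\tr H_A|+M\xi^2/2$. The last follows from $\|v'+\B W^Tu_\xi\|\le\mathfrak e\le\sqrt\Delta$.
\end{proof}

Lemma~\ref{dom} is only an inequality. We now show that it loses very little, even after biasing by $P_q$.

\begin{lem}\label{transfer}
Let $F=F(\varphi,W,H_B)$ satisfy $0\le F\le P_q(\varphi)$. Then
\begin{gather}
\tilde\mu\Big[\chi\sum_{x\in A}|\varphi(x)|^{2q}\Delta_x\Big]\le C\varepsilon_n,\qquad
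\big|\tilde\mu[\chi F]-\hat\mu[F]\big|\le C\varepsilon_n,\label{T1}\\
\mu_{n+1}\big|U(\psi_A)-\chi U(\sqrt m\,\varphi)\big|\le C\lambda^q\varepsilon_n .\label{T2}
\end{gather}
\end{lem}

\begin{proof}
We use \eqref{spine} at level $n+1$, where the sites of $A$ contribute half of the sum. On its right side, $\tr H_A$ is the sum of $H_{oo}=E+\Sigma_{n+1}$ and $M-1$ standard Gaussians. Since $|y|\rho(y)$ is bounded, the variable $w_{n+1}(1+|\tr H_A|)/M$ has $L^{100}$ norm at most $CM^{-1/2}$. By Lemma~\ref{point}, H\"older's inequality and \eqref{eps},
\begin{equation}\label{chiloss}
\E[w_{n+1}\Lambda(1-\chi)]\le C\varepsilon_n .
\end{equation}
Lemma~\ref{dom}, Lemma~\ref{point} and \eqref{spine} now give
\begin{align*}
\mu_n[P_q]\ \ge\ \tilde\mu[\chi P_q(\varphi)]\ &\ge\ \tilde\mu\Big[\chi\sum_x|\varphi(x)|^{2q}(1-\Delta_x)\Big]\\
&\ge\ \E\big[w_{n+1}\chi R_n^{-p}(1-C\Delta);\,\Delta\le c_0\big]\ \ge\ \mu_n[P_q]-C\varepsilon_n .
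\end{align*}
The last step uses \eqref{eps}, \eqref{chiloss}, and the bound $R_n^{-p}|w_{n+1}-w_n|\le\Delta/M$ on $\{\Delta<1\}$. This chain proves the first part of \eqref{T1}. It also proves the second, once Lemma~\ref{dom} is applied to both $F$ and $P_q(\varphi)-F$.

By \eqref{Ulip} and Lemma~\ref{point}, the integrand in \eqref{T2} is at most
$$C\lambda^q\sum_{x\in A}\Big[(1-\chi+\Delta_x)|\psi(x)|^{2q}+\chi m|\varphi(x)|^{2q}\Delta_x\Big].$$
The first terms integrate to at most $C\varepsilon_n$ by \eqref{spine}, \eqref{eps} and \eqref{chiloss}. The last terms do so by \eqref{T1}.
\end{proof}

We can now prove \eqref{S2}. Let $\tau:=\frac14(1\wedge b^{1/14})$, and write $\approx$ for equality up to $C\lambda^qb^{15/14}\bar\theta_n$. Errors of size $\lambda^q\varepsilon_n/\tau$ and $\lambda^qb\tau\bar\theta_n$ are thus negligible. Put
$$U_n(s):=1-f_n(s\lambda),\qquad V(s,\varphi):=U(\sqrt s\,\varphi)/s,\qquad \Delta_*:=\min_{x\in A}\Delta_x .$$
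By \eqref{Ulip}, and because $q\ge2$, we have $V+|\partial_sV|\le C\lambda^qP_q(\varphi)$. By Lemma~\ref{point} and \eqref{T1},
\begin{equation}\label{mS}
|m-S|\le C\Delta_*\ \text{ on }\{\chi>0\},\qquad \tilde\mu[\chi P_q(\varphi)\Delta_*]\le C\varepsilon_n .
\end{equation}
The definition of $U$ and the symmetry between $A$ and $B$ give
\begin{equation}\label{split}
\mu_{n+1}[U(\psi)]=2\mu_{n+1}[U(\psi_A)]-\mu_{n+1}[U(\psi_A)U(\psi_B)] .
\end{equation}

\emph{The linear term.} Using \eqref{T2}, \eqref{mS}, \eqref{T1} and \eqref{resb} in turn,
\begin{align}
2\mu_{n+1}[U(\psi_A)]&\approx\tilde\mu[\chi V(m,\varphi)]\approx\tilde\mu[\chi V(S,\varphi)]\approx\hat\mu[V(S,\varphi)]\nonumber\\
&\approx\varrho_nU_n(1)+\varrho_nh\int_0^1\big(U_n(s)-sU_n(1)\big)\,\nu(ds).\label{lin}
\end{align}

\emph{The quadratic term.} Apply \eqref{T2} to each half. Since all factors lie in $[0,1]$,
$$2\mu_{n+1}[U(\psi_A)U(\psi_B)]\approx2\mu_{n+1}\big[\chi U(\sqrt m\,\varphi)\,\chi'U(\sqrt{1-m}\,\varphi')\big].$$
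Let $k(s)$ equal $0$ for $s\le\tau$ and $1$ for $s\ge2\tau$, and be linear in between. The function $U^\tau(s,\phi):=k(s)U(\sqrt s\,\phi)$ is $C/\tau$-Lipschitz in $s$.

We first insert the factor $k(1-m)$. By symmetry, the cost is at most
$$2\mu_{n+1}\big[\chi U(\sqrt m\,\varphi);\,m\le2\tau\big]\le C\lambda^q\tau\,\tilde\mu[\chi P_q(\varphi)(1-m)]\le C\lambda^q\tau\,b\,\bar\theta_n .$$
Here we used \eqref{mS}, Lemma~\ref{dom}, and the bound $\E(1-S)\le Cb$ from \eqref{resb}. Next we replace $m$ by $S$, using \eqref{mS}. This gives
\begin{equation}\label{quad1}
2\mu_{n+1}[U(\psi_A)U(\psi_B)]\approx\tilde\mu\big[\chi V(S,\varphi)\;\chi'U^\tau(1-S,\varphi')\big].
\end{equation}

We claim that $\chi'U^\tau(1-S,\varphi')$ may be replaced by $U^\tau(1-S,\phi)$. Both vanish unless $\|v_\varphi\|^2\ge\tau$, so assume this. Suppose also that $|I|\le1$, that $\|v^{\far}\|^2\le\tau/10$, and that $\Delta_*\le c_1\tau$ for a small absolute constant $c_1$. Then $I$ has exactly one element $i$, and nine tenths of $\|v_\varphi\|^2$ lie along $\phi=\phi_i$. By the last assertion of Lemma~\ref{point}, $\psi$ is matched on the side of $B$, with $\varphi'=\pm\phi$ and $\chi'=\chi_i$.

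In all cases, therefore, the two expressions differ by at most
$$\frac{\Delta_*}{c_1\tau}+|I|(|I|-1)+\frac{10\|v^{\far}\|^2}{\tau}+\sum_{i\in I}(1-\chi_i).$$
Integrate this against $\lambda^q\chi P_q(\varphi)\,d\tilde\mu$. The first term is negligible by \eqref{mS}. The others are functions of $(\varphi,W,H_B)$, and are negligible by Lemma~\ref{dom} and \eqref{resa}. This proves the claim.

Now \eqref{quad1}, \eqref{T1} and \eqref{resb} give
\begin{align}
2\mu_{n+1}[U(\psi_A)U(\psi_B)]&\approx\hat\mu\big[V(S,\varphi)U^\tau(1-S,\phi)\big]
\approx\varrho_nh\int_0^1U_n(s)\,k(1-s)\,U_n(1-s)\,\nu(ds)\nonumber\\
&\approx\varrho_nh\int_0^1U_n(s)U_n(1-s)\,\nu(ds).\label{quad2}
\end{align}
In the last step we used $U_n(1-s)\le C\lambda^q(1-s)^q\bar\theta_n$.

Insert \eqref{lin} and \eqref{quad2} in \eqref{split}. Since $\nu$ is symmetric about $\frac12$, we obtain
$$\varrho_{n+1}(1-f_{n+1})\approx\varrho_n(1-f_n-h\Q f_n).$$
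The right side is $O(\lambda^q\bar\theta_n)$ by \eqref{Qbound}. Lemma~\ref{dos} and \eqref{thetabar} complete the proof of \eqref{S2}. \qed

\section{Proof of Theorems \ref{main} and \ref{kinetic}}

Let $T_tf(\lambda):=\E\prod_if(\lambda X_i(t))$ and $\|f\|_q:=\sup_\lambda\lambda^{-q}|f(\lambda)|$. For $[0,1]$-valued functions,
$$\|T_tf-T_t\tilde f\|_q\le e^{-t\Phi(p)}\|f-\tilde f\|_q .$$
Consider the functions $f=1-\E U(\psi)$ with $\psi$ a random sequence such that $\E P_q(\psi)\le L$. This class is preserved by the semigroup $T_t$. On it we have the FKPP equation
$$T_hf=f+\int_0^h\Q T_sf\,ds,$$
compare~\cite{BHK}. For a finite dislocation measure this follows by conditioning on the first split. It extends to $\nu$ by truncation, \eqref{Qbound} and dominated convergence.

By \eqref{Qbound}, $\|T_sf-f\|_q\le CLs$. For two functions in the class,
$$\|\Q f-\Q\tilde f\|_q\le C\int_0^1\min\big(\|f-\tilde f\|_q,\,Ls,\,L(1-s)\big)\,\nu(ds)\le C\big(L\|f-\tilde f\|_q\big)^{1/2}.$$
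Hence $\|T_hf-f-h\Q f\|_q\le CLh^{3/2}$. Combine this with \eqref{S1} and \eqref{S2}, and sum over the levels. We obtain
\begin{equation}\label{duh}
\|f_n-T_{t_n-t_k}f_k\|_q\le Ce^{-t_n\Phi(q-1)}\sum_{j=k}^{n-1}b_j^{15/14},\qquad 0\le k\le n .
\end{equation}
Note that $f_0=e^{-g}$.

By Lemma~\ref{dos}, $t_n-t$ converges in case (A) and tends to zero in case (B). We may therefore prove Theorem~\ref{main} with $t_n$ in place of $t$. In case (A) we have $t_n\to\infty$ and $t_n\le C\log(n+1)$.

\begin{proof}[Proof of Theorem~\ref{kinetic}]
Here $t_n\to t_*$ by Lemma~\ref{dos}, and $nb^{15/14}\to0$. Apply \eqref{duh} with $q=2$ and $k=0$. It shows that $P_2,P_3,\dots$ converge jointly in law to the power sums of $X(t_*)$. Ranked non-negative sequences with sum at most one form a compact space under pointwise convergence. On this space the power sums are continuous and separate points.
\end{proof}

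\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Take $g(y)=y^q$ and $\lambda^q=ye^{t_n\Phi(p)}$. Since $\Phi(p)/q<\Phi'(\p)$, the main theorem of~\cite{KLM} shows that $\lambda X_1(t_n-t_k)\to0$ in probability for fixed $k$. Moreover $-\log f_k(s)\sim s^q\,\bE_k[P_q]$ as $s\downarrow0$. Hence
$$T_{t_n-t_k}f_k(\lambda)\ \longrightarrow\ \E\exp\big(-y\,e^{t_k\Phi(p)}\bE_k[P_q]\,M_q\big).$$
In case (B) apply \eqref{duh} with $k=0$. In case (A) let $n\to\infty$ and then $k\to\infty$, and use \eqref{S1}.
\end{proof}

For the remaining parts we need two results of Madaule~\cite{Mad}. Fix $d>0$. The points $V=-\q\log X_i(kd)-kd\,\Phi(\p)$ form generation $k$ of a non-lattice branching random walk. In its first generation $\E\sum e^{-V}=1$ and $\E\sum Ve^{-V}=0$, and $\sum(1+V^2)e^{-V}$ is bounded. Under these hypotheses the following hold.
\begin{itemize}
\item[(M1)] As $t\to\infty$ in $d\,\mathbb N$, the point process $\{X_i(t)/a(t)\}$ on $(0,\infty)$ converges in law to $\{Z^{1/\q}\pi_kD_{kl}\}_{k,l}$. Here $\{\pi_k\}$ is Poisson with intensity proportional to $y^{-1-\q}dy$, and the $\{D_{kl}\}_l$ are i.i.d.\ point processes with largest point $1$. These objects and $Z$ are independent.
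\item[(M2)] Let $q>\q$ and $\Xi_q(t):=\sum_i(X_i(t)/a(t))^q$. There is $\vartheta\in(0,1)$ with $\sup_t\E\,\Xi_q(t)^\vartheta<\infty$.
\end{itemize}
The bound (M2) passes from integer to real $t$ because $\sum_iX_i(t)^q$ is nonincreasing.

\begin{lem}\label{deco}
Let $r>\q$, let $\mathcal N$ be a random variable in $(0,1]$, and let $f(\lambda)=\E e^{-(\lambda\mathcal N)^r}$. There is a finite constant $c(\mathcal N)\ge C^{-1}\E\mathcal N^{\q}$ such that, for all $y>0$,
$$T_tf(y/a(t))\to\E\exp\big(-c(\mathcal N)y^{\q}Z\big)\qquad\text{as }t\to\infty .$$
\end{lem}

\begin{proof}
The left side is the Laplace transform at $y^r$ of $\sum_i(\mathcal N_iX_i(t)/a(t))^r$, where the $\mathcal N_i$ are independent copies of $\mathcal N$. Apply (M2) with an exponent in $(\q,r)$. It shows that fragments of size outside $[\epsilon a(t),a(t)/\epsilon]$ contribute little, in probability and uniformly in $t$, when $\epsilon$ is small.

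By (M1), the sum therefore converges in law along $d\,\mathbb N$ to the finite variable $Z^{r/\q}\sum_k\pi_k^r\Gamma_k$, where $\Gamma_k=\sum_l(D_{kl}\mathcal N_{kl})^r$. Campbell's formula gives the stated limit, with a constant proportional to $\E\Gamma_1^{\q/r}\ge\E\mathcal N^{\q}$. Finally, a continuous function of $t$ that converges along $d\,\mathbb N$ for every $d>0$ converges at infinity~\cite{King}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
Call the exponent $r>\q$, and take $g(y)=y^r$. We must show that
\begin{equation}\label{goal}
f_n(y/a(t_n))\to\E\exp(-c_ry^{\q}Z)\quad\text{for some }c_r\in(0,\infty).
\end{equation}
In case (B), use \eqref{duh} with $q=\q$ and $k=0$. Since $\q\Phi'(\p)=\Phi(\p)$, the error at $\lambda=y/a(t_n)$ is at most
$$Cy^{\q}(nb)^{3/2}\,nb^{15/14}=Cy^{\q}(n^{35}b^{36})^{1/14},$$
which tends to zero. Lemma~\ref{deco} with $\mathcal N=1$ gives \eqref{goal}.

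In case (A) the first levels cause errors of order one, so we start at a later level. Choose $q\in(\q,r)$ so close to $\q$ that \eqref{duh} gives
$$\|f_l-T_{t_l-t_k}f_k\|_q\le Ck^{-1/15}a(t_l)^q\qquad\text{for }1\le k\le l\le2k .$$
This is possible because $t_l\le C\log(l+1)$. Note that $a(t_l)\,a(t_n-t_l)\le a(t_n)$. So for $l\le n$, (M2) gives
$$\big|T_{t_n-t_l}f_l-T_{t_n-t_k}f_k\big|(y/a(t_n))\le\E\Big[1\wedge Ck^{-1/15}y^q\,\Xi_q(t_n-t_l)\Big]\le C(k^{-1/15}y^q)^\vartheta .$$
Summing over the levels $k,2k,4k,\dots$ up to $n$, we find
\begin{equation}\label{dyad}
\big|f_n-T_{t_n-t_k}f_k\big|(y/a(t_n))\le C(k^{-1/15}y^q)^\vartheta .
\end{equation}

Let $\mathcal N^{(k)}$ have the law of $P_r^{1/r}$ under $\bP_k$, and put $c^{(k)}=e^{t_k\Phi(\p)}c(\mathcal N^{(k)})$. By Lemma~\ref{deco} and monotonicity in $y$, the second term in \eqref{dyad} tends to $\E\exp(-c^{(k)}y^{\q}Z)$ as $n\to\infty$. Therefore $c^{(k)}$ converges to some $c_r\in[0,\infty]$, the convergence in \eqref{goal} holds, and
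\begin{equation}\label{ck}
\big|\E\exp(-c_ry^{\q}Z)-\E\exp(-c^{(k)}y^{\q}Z)\big|\le C(k^{-1/15}y^q)^\vartheta .
\end{equation}
Letting $y\downarrow0$ shows that $c_r<\infty$.

To see that $c_r>0$, take $2\le q_1<q_2<\q$ and note that
$$P_r^{1/r}\ge\max_x\psi(x)^2\ge(P_{q_2}/P_{q_1})^{1/(q_2-q_1)} .$$
Apply part (ii) with $q_1$ and $q_2$ close to $\q$. For every $\epsilon>0$ this gives $c^{(k)}\ge k^{-\epsilon}$ for large $k$. Now take $y=k^{\epsilon/\q}$ in \eqref{ck}, with $\epsilon$ small. The right side tends to zero, while the second expectation is at most $\E e^{-Z}<1$. So $c_r\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Let $L_n=\max_x\psi(x)^2/a(t_n)$ and $L_{n,r}=P_r^{1/r}/a(t_n)$. For $r>3>\q$,
$$L_n\le L_{n,r}\le L_n^{1-3/r}L_{n,3}^{3/r}.$$
By part (iii) with exponents $3$ and $4$, the sequence $\log L_n$ is tight. It follows that $\log(L_{n,r}/L_n)\to0$ in probability as $r\to\infty$, uniformly in large $n$.

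Let $L$ be a subsequential limit of $L_n$. At continuity points $y$ of its law,
$$\PP(L\le y)=\lim_{r\to\infty}\lim_{n\to\infty}\bE_n\exp\big(-(L_{n,r}/y)^r\big)=\lim_{r\to\infty}\E\exp(-c_ry^{-\q}Z).$$
Since $0<L<\infty$, the constants $c_r$ converge to some $c\in(0,\infty)$. This identifies the law of $L$.
\end{proof}

\section{Physical heuristics}

This section is informal. In case (B) we have $t=\sqrt{2/\pi}\,\rho(E)\,b\log_2N$. The decay $e^{-t\Phi(q-1)}$ of the mean of $P_q$ therefore corresponds to
$$\tau(q)=\frac{2\sqrt2\,\rho(E)\,b}{\log2}\;\frac{\Gamma(q-\frac12)}{\Gamma(q-1)} .$$
This is the real symmetric form of the exponent found in~\cite{ME,FOR}. The equation $\q\tau'(\q)=\tau(\q)$ is the one that defines $\p$. So Theorem~\ref{main}(i) agrees with \eqref{FGpred}, except that $\log\log N$ is replaced by $\log(b\log N)$. This is natural. An eigenvector resonates about once in every $1/b$ levels, so the underlying branching random walk has about $t$ generations. The factor $Z$ records its first generations and supplies the random shift.

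In case (A), $t$ is a multiple of $\log\log N$ up to a bounded term. Then \eqref{S1} says that the mean of $P_q$ decays as a power of $\log N$, with an exponent that is nonlinear in $q$. This is the logarithmic multifractality predicted in~\cite{CGGL}. The exponents are exact for every $b$, because the first levels affect only the constants.

We have not optimised the exponent $35/36$. Some restriction is needed for our explicit centring, since one expects $\Phi$ to have corrections of relative order $b$. For fixed $b$ these come from resonances among three or more eigenvalues, and they accumulate over the levels. We expect Theorem~\ref{main} to hold there with another $\Phi$ and another $Z$.

\section{Appendix on Resolvents}

Consider a real symmetric $k\times k$ matrix whose diagonal entries are independent standard Gaussians, independent of its other entries. The estimates of Wegner and Minami, see~\cite{CGK}, state that the number $\mathcal M$ of its eigenvalues in an interval $J$ satisfies
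\begin{equation}\label{WM}
\E\mathcal M\le Ck|J|,\qquad \E\mathcal M(\mathcal M-1)\le C(k|J|)^2 .
\end{equation}

We also use a deterministic fact. If $G(\eta)$ is the resolvent at $E+i\eta$ of a real symmetric matrix, then
\begin{equation}\label{realaxis}
\eta|\tr G(\eta)|\le\tfrac12\quad\Longrightarrow\quad\|G(0)\|_*\le3/\eta .
\end{equation}
Indeed, let $E+\xi_i$ be the eigenvalues. The imaginary part gives $\sum_i\eta^2/(\xi_i^2+\eta^2)\le\frac12$. So all $|\xi_i|\ge\eta$, and $\sum_i\eta^2/\xi_i^2\le1$. It remains to use $|\xi^{-1}-(\xi-i\eta)^{-1}|\le\eta/\xi^2$.

The next proof decouples one diagonal entry at a time, in the spirit of~\cite{CGK}.

\begin{lem}\label{trace}
Consider a real symmetric matrix whose diagonal entries at the sites $y\in D$ are independent Gaussians with standard deviations $1/s_y$. Let all other entries be deterministic. For $a_y\in[0,1]$ put $\mathcal X=\eta\sum_{y\in D}a_yG_{yy}(\eta)$ and $\alpha=\eta\sum_{y\in D}a_ys_y$. Then
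$$\E|\mathcal X|^{2k}\le C_k(\alpha+\alpha^{2k})\qquad\text{for all }k\in\mathbb N .$$
If $D$ contains all sites, then $\PP(\|G(0)\|_*>L)\le C\sum_ys_y/L$ for all $L>0$.
\end{lem}

\begin{proof}
Let $\mathcal X^y$ be the same sum for the matrix with site $y$ deleted. Deleting $y$ changes $G_{xx}$ by $G_{xy}^2/G_{yy}$, and $\eta\sum_x|G_{xy}|^2=\im G_{yy}$. Hence
$$|\mathcal X-\mathcal X^y|\le\im G_{yy}/|G_{yy}|\le1 .$$
The average of $G_{yy}$ over the diagonal entry at $y$ is a value of the Stieltjes transform of a Gaussian density. Its modulus is therefore at most $Cs_y$.

Let $F(z)=\bar z|z|^{2k-2}$. Then
$$|G_{yy}|\,|F(\mathcal X)-F(\mathcal X^y)|\le C_k\,(1+|\mathcal X^y|)^{2k-2}\,\im G_{yy}.$$
Since $\mathcal X^y$ does not depend on the entry at $y$, we get $|\E[G_{yy}F(\mathcal X)]|\le C_ks_y\E(1+|\mathcal X|)^{2k-1}$. Multiply by $\eta a_y$ and sum over $y$. This gives $\E|\mathcal X|^{2k}\le C_k\alpha\,\E(1+|\mathcal X|)^{2k-1}$, and the first claim follows from H\"older's inequality. The second follows from the case $k=1$ and \eqref{realaxis} with $\eta=3/L$.
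\end{proof}

\begin{lem}\label{dos}
We have $1/C\le\varrho_n\le1$ and $|\varrho_{n+1}-\varrho_n|\le Cb_n^2$.
\end{lem}

\begin{proof}
By \eqref{spine}, $\varrho_n=\E\rho(E+\Sigma_n)\le1$. For the lower bound it suffices that $\Sigma_n$ be tight, uniformly in $n$. Let $\mathcal D$ be the diagonal matrix equal to $\sigma_j$ on $B_j$. Then $\Sigma_n=\langle\zeta,\mathcal DG_n\mathcal D\zeta\rangle$, with $\zeta$ a standard Gaussian vector independent of $G_n$. Off the root, $\mathcal DG_n\mathcal D$ is the inverse of a matrix as in Lemma~\ref{trace}, with $\sum_ys_y=\tr\mathcal D^2\le2b_0^2$. So $\|\mathcal DG_n\mathcal D\|_*$ is tight, and hence so is $\Sigma_n$.

For the increment, let $N=2^{n+1}$ and $\gamma=\gamma_N$. Replace the block $W$ of $H_{n+1}$ by a Brownian motion $W_s$, $0\le s\le1$, with $W_1=W$. Let $H_s$ be the resulting matrix and $H^\circ_s$ its traceless part. The density of states $N^{-1}\E\tr\gamma(E-H_s^\circ)$ equals $\varrho_n$ at $s=0$ and $\varrho_{n+1}$ at $s=1$. By It\^o's formula, its derivative in $s$ has modulus at most
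$$\frac{C\sigma_n^2}{N}\,\E\sum_{i,j}\Big|\frac{\gamma'(\xi_i)-\gamma'(\xi_j)}{\xi_i-\xi_j}\Big| ,$$
where the $\xi_i$ are the eigenvalues of $E-H_s^\circ$. Each divided difference is at most $CN[(\gamma*\gamma)(\xi_i)+(\gamma*\gamma)(\xi_j)]$. By \eqref{WM}, $\E\sum_i(\gamma*\gamma)(\xi_i)=\E\tr\gamma(E-H_s)\le CN$. So the derivative is $O(\sigma_n^2N^2)=O(b_n^2)$.
\end{proof}

The following lemma holds for every realisation of $H_j$, however degenerate.

\begin{lem}\label{stab}
For $j\le n$ and $k\in\mathbb N$ we have $\E\big[(R_j(\sigma_j)/R_n(\sigma_j))^k\mid\F_j\big]\le C_k$.
\end{lem}

\begin{proof}
Condition on $\F_j$. Let $L\ge1$ and $\eta=L\sigma_j$, and write $u=u_j(\eta)$ and $u'=u_n(\eta)$. Let $O$ be a real matrix whose columns, at most two in number, are an orthonormal basis for the span of the real and imaginary parts of $u$.

Let $W$ be the block of $H_n$ between $A_j$ and $A_n\setminus A_j$, and put $\Gamma=W^TO$. Extend $O$ and $\Gamma$ by zero to $A_n$, and write
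$$H_n=\tilde H+O\Gamma^T+\Gamma O^T .$$
The columns of $W$ are isotropic Gaussian vectors. So $\Gamma$ is independent of $\tilde H$, and its entries are independent with standard deviation $\sigma_i$ on $B_i$.

Let $\tilde G$ be defined from $\tilde H$ as $G_n(\eta)$ is defined from $H_n$. Both $(\tilde H-E-i\eta)u$ and $(H_n-E-i\eta)u'$ vanish off the root, and $u(o)=u'(o)$. Therefore
$$u'-u=-\tilde GO\,\Gamma^Tu'-\tilde G\Gamma\,O^Tu' .$$
Suppose that
\begin{equation}\label{three}
\|\Gamma^T\tilde GO\|,\qquad \|\tilde G\Gamma\|,\qquad \eta^{-1}\|\Gamma^T\tilde G\Gamma\|
\end{equation}
are all at most $\frac12$. Multiplying the identity by $\Gamma^T$ and using $\Gamma^Tu=0$ gives $\|\Gamma^Tu'\|\le\eta\|u'\|$. Since $\|\tilde G\|\le1/\eta$, the identity then gives $\|u\|\le3\|u'\|$. By \eqref{mono},
$$R_j(\sigma_j)\le L^2R_j(\eta)\le9L^2R_n(\eta)\le9L^2R_n(\sigma_j).$$

It remains to estimate \eqref{three}. Let $\mathcal D$ be the diagonal matrix equal to $\sigma_i/\sigma_j\le2^{j-i}$ on $B_i$ for $j\le i<n$, and to zero on $A_j$. Put $\mathcal X=\eta\tr(\mathcal D^2\tilde G)$. Then $\eta^2\|\tilde G\mathcal D\|_{\HS}^2=\im\mathcal X$. Given $\tilde H$, the standard moment bounds for Gaussian linear and quadratic forms show that the three quantities have $L^k$ norms at most
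$$C_kL^{-1},\qquad C_kL^{-1}|\mathcal X|^{1/2},\qquad C_kL^{-2}(1+|\mathcal X|).$$
Apply Lemma~\ref{trace} to the diagonal entries outside $A_j$. Since $\eta\tr\mathcal D^2\le2Lb_j$, the $L^k$ norm of $\mathcal X$ is at most $C_kL$. So all three quantities have $L^k$ norm at most $C_kL^{-1/2}$. Hence $\PP(R_j(\sigma_j)>9L^2R_n(\sigma_j)\mid\F_j)\le C_kL^{-k/2}$ for every $k$.
\end{proof}

Our last lemma switches the coupling on along a Brownian motion. Resolvent flows of this kind were used for the ultrametric ensemble in~\cite{SW}.

\begin{lem}\label{ito}
Let $\A,\B$ be real symmetric matrices with $\|\A\|_*\le\alpha$ and $\|\B\|_*\le\beta$, and let $u$ be a unit vector. Let $W$ have independent $N(0,\sigma^2)$ entries, and suppose that $0<\kappa:=\sigma^2\alpha\beta\le1$. On an extension of the probability space there is an event $\Omega$ with $\PP(\Omega^c)\le C\kappa$ and the following property. On $\Omega$ the equations $u'=u-\A Wv'$ and $v'=-\B W^Tu'$ have a unique solution, and
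$$\E\big[\|u'-u\|^2;\Omega\big]\le C\kappa^2,\quad
\E\big[\|v'+\B W^Tu\|^2;\Omega\big]\le C\kappa\sigma^2\beta^2,\quad
\E\big[\langle u,Wv'\rangle^2;\Omega\big]\le C\sigma^4\beta^2 .$$
The constant $C$ is absolute.
\end{lem}

\begin{proof}
Let $r=\sqrt\kappa$. Replace $\A,\B,W,v'$ by $r\A/\alpha$, $r\B/\beta$, $W/\sigma$, $rv'/(\sigma\beta)$. This reduces the lemma to the case $\sigma=1$ and $\alpha=\beta=r$.

Let $W_s$ be a standard matrix Brownian motion with $W_1=W$. Put $\G_0=\A\oplus\B$, $y_0=(u,0)$, and
$$J_s=\begin{pmatrix}0&W_s\\W_s^T&0\end{pmatrix},\qquad \G_s=(1+\G_0J_s)^{-1}\G_0,\qquad y_s=(1+\G_0J_s)^{-1}y_0,\qquad \delta_s=-\langle y_0,J_sy_s\rangle .$$
Then $y_1=(u',v')$ and $\delta_1=-\langle u,Wv'\rangle$. The matrix $\G_s$ is symmetric, and It\^o's formula gives
$$d\G=-\G\,dJ\,\G+\G\mathcal S\G\,ds,\qquad dy=-\G\,dJ\,y+\G\mathcal Sy\,ds,\qquad d\delta=-\langle y,dJ\,y\rangle+\langle y,\mathcal Sy\rangle\,ds,$$
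where, in block form,
$$\mathcal S=\begin{pmatrix}(\tr\G_{BB})\,\mathrm{Id}&\G_{AB}\\\G_{BA}&(\tr\G_{AA})\,\mathrm{Id}\end{pmatrix}.$$

Let $\|\G\|_\circ=\|\G\|_{\HS}+|\tr\G_{AA}|+|\tr\G_{BB}|$, so that $\|\G_0\|_\circ\le2r$. Let $T$ be the first time at which $\|\G_s\|_\circ=3r$ or $\|y_s\|=2$. The inverse $(1+\G_0J_s)^{-1}=1-\G_sJ_s$ exists up to time $T$.

Before $T$ we have $\|\mathcal S\|\le Cr$. So the drift of $\G$ is $O(r^3)$ in trace norm, and the drift of $y$ is $O(r^2)$. For deterministic matrices $L,L'$,
$$\E\|LJ_1L'\|_{\HS}^2\le4\|L\|_{\HS}^2\|L'\|_{\HS}^2,\qquad \E(\tr LJ_1)^2\le4\|L\|_{\HS}^2 .$$
By It\^o's isometry it follows that, for $s\le1$,
$$\E\|\G_{s\wedge T}-\G_0\|_\circ^2\le Cr^4,\qquad \E\|y_{s\wedge T}-y_0\|^2\le Cr^2 .$$
Thus $\Omega:=\{T>1\}$ satisfies $\PP(\Omega^c)\le Cr^2$.

Inserting these bounds in the equation for $y$ gives
$$\E\|y_{1\wedge T}-y_0+\G_0J_{1\wedge T}y_0\|^2\le Cr^4 .$$
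Since $\G_0J_1y_0=(0,\B W^Tu)$, this proves the first two estimates. Finally, $\langle y,dJ\,y\rangle=2\langle y_A,dW\,y_B\rangle$, and the stopped process $y_B$ has mean square at most $Cr^2$. The drift of $\delta$ is $O(r)$. Hence $\E\delta_{1\wedge T}^2\le Cr^2$, which is the third estimate.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Aid} E. A\"id\'ekon. Convergence in law of the minimum of a branching random walk. \emph{Ann. Probab.} 41 (2013), 1362--1426.
\bibitem{BHK} J. Berestycki, S. C. Harris and A. E. Kyprianou. Traveling waves and homogeneous fragmentation. \emph{Ann. Appl. Probab.} 21 (2011), 1749--1794.
\bibitem{Ber03} J. Bertoin. The asymptotic behavior of fragmentation processes. \emph{J. Eur. Math. Soc.} 5 (2003), 395--416.
\bibitem{Ber06} J. Bertoin. \emph{Random Fragmentation and Coagulation Processes.} Cambridge University Press, 2006.
\bibitem{BR} J. Bertoin and A. Rouault. Discretization methods for homogeneous fragmentations. \emph{J. London Math. Soc.} 72 (2005), 91--109.
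\bibitem{CGGL} W. Chen, O. Giraud, J. Gong and G. Lemari\'e. Quantum logarithmic multifractality. arXiv:2312.17481. See also arXiv:2405.10975.
\bibitem{CGK} J.-M. Combes, F. Germinet and A. Klein. Generalized eigenvalue-counting estimates for the Anderson model. \emph{J. Stat. Phys.} 135 (2009), 201--216.
\bibitem{Dad} B. Dadoun. Asymptotics of self-similar growth-fragmentation processes. \emph{Electron. J. Probab.} 22 (2017).
\bibitem{FYY} J. Fan, F. Yang and J. Yin. Localization lengths of power-law random band matrices. arXiv:2604.12248.
\bibitem{FG} Y. V. Fyodorov and O. Giraud. High values of disorder-generated multifractals and logarithmically correlated processes. \emph{Chaos Solitons Fractals} 74 (2015), 15--26.
\bibitem{FKW} Y. V. Fyodorov, A. Kupiainen and C. Webb. Towards rigorous analysis of the Levitov--Mirlin--Evers recursion. arXiv:1509.01366.
\bibitem{FOR} Y. V. Fyodorov, A. Ossipov and A. Rodriguez. The Anderson localization transition and eigenfunction multifractality in an ensemble of ultrametric random matrices. \emph{J. Stat. Mech.} (2009), L12001.
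\bibitem{FSS} Y. V. Fyodorov, M. Shcherbina and T. Shcherbina. Eigenvector occupation statistics and extremes in the Rosenzweig--Porter model. arXiv:2611.12858.
\bibitem{King} J. F. C. Kingman. Ergodic properties of continuous-time Markov processes and their discrete skeletons. \emph{Proc. London Math. Soc.} 13 (1963), 593--604.
\bibitem{KLM} A. Kyprianou, F. Lane and P. M\"orters. The largest fragment of a homogeneous fragmentation process. \emph{J. Stat. Phys.} 166 (2017), 1226--1246.
\bibitem{Lev} L. S. Levitov. Delocalization of vibrational modes caused by electric dipole interaction. \emph{Phys. Rev. Lett.} 64 (1990), 547--550.
\bibitem{Mad} T. Madaule. Convergence in law for the branching random walk seen from its tip. \emph{J. Theoret. Probab.} 30 (2017), 27--63.
\bibitem{ME} A. D. Mirlin and F. Evers. Multifractality and critical fluctuations at the Anderson transition. \emph{Phys. Rev. B} 62 (2000), 7920--7933.
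\bibitem{SW} P. von Soosten and S. Warzel. The phase transition in the ultrametric ensemble and local stability of Dyson Brownian motion. \emph{Electron. J. Probab.} 23 (2018).
\end{thebibliography}

\end{document}
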